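# Two-sided bounds on the number of bound states, and the exact range of Weyl's law in the critical dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the potentials $V\ge0$ on $\mathbb R^2$ for which $-\Delta-\alpha V$ has $O(\alpha)$ negative eigenvalues, and those for which Weyl's law holds. No symmetry or regularity is assumed, and the criteria involve only the integrals of $V$ over discs. This solves a problem stated by Laptev and Solomyak. The same criteria hold for $(-\Delta)^{d/2}-\alpha V$ on $\mathbb R^d$. They rest on an explicit two-sided estimate for the number of bound states of $(-\Delta)^s-V$, valid for every $s\ge d/2$. That estimate follows from a localization theorem valid for every $s>0$ and for potentials of either sign.

## 1. Introduction

Let $d\ge1$, $s>0$, and let $V\in L^1_{\rm loc}(\mathbb R^d)$ be real. Put $\mathcal E(u)=\int|\xi|^{2s}|\hat u|^2d\xi$. Let $N(V)$ be the supremum of the dimensions of the subspaces of $C_c^\infty(\mathbb R^d)$ on which $\mathcal E(u)-\int V|u|^2$ is negative definite. When this form is semibounded and closable, $N(V)$ is the total multiplicity of the negative spectrum of $(-\Delta)^s-V$.

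### Previous results

Suppose $V\ge0$. For $s<d/2$, the Cwikel–Lieb–Rozenblum bound shows that Weyl's law holds whenever $V\in L^{d/2s}$. Two-sided estimates by disjoint cubes are due to Fefferman and Phong [7] and Kerman and Sawyer [11] for $s=1$, $d\ge3$. Nursultanov and Rozenblum [16] recently obtained two-sided estimates for integer $s<d/2$. For $s=d=1$, the potentials with semiclassical growth were characterized in [14].

The critical case $d=2$, $s=1$ is harder.

- Sufficient conditions for $N(\alpha V)=O(\alpha)$ were found by Solomyak [19], Birman and Laptev [3], Grigor'yan and Nadirashvili [8], and Shargorodsky [18]. They combine logarithmic moments with $L^p$ or $L\log L$ type norms. Solomyak's moment condition is necessary, but the norm conditions are not [18].
- Weyl's law can fail even when $N(\alpha V)=O(\alpha)$ [3].
- Laptev and Solomyak found necessary and sufficient conditions for both properties when $V$ is radial [12], and extended this to potentials whose non-radial part satisfies a mixed-norm condition [13]. For general $V$, they note in [13] that the exhaustive description of the two classes "is unknown till now".

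For general $s\ge d/2$, Breteaux, Faupin and Grasselli [4] proved upper bounds by weighted norms of $V^{1/2}$, complementing those of Egorov and Kondratiev [6] for integer $s$. At the critical order, Weyl laws on closed manifolds are known for $L\log L$ potentials; see [17].

### The criterion

Let $s=d/2$, $0\le V\in L^1$ and $V\neq0$. Put $d\mu=V\,dx$ and $m_j=2^{-j}\mu(\mathbb R^d)$. For $j\ge1$, let $r_j(x)$ be the least $r$ with $\mu(B(x,r))=m_j$. Define, for $j\ge1$ and $k\ge0$,
$$\ell_j(x)=\log\frac{r_j(x)}{r_{j+1}(x)},\qquad \Phi_j(x)=m_j(\ell_j(x)-1)_+,\qquad \zeta_k=2^k\mu\{2^k\le\log|x|<2^{k+1}\},$$
and set
$$\mathcal C(\alpha)=\sum_{j\ge1}\frac{\mu\{\alpha\Phi_j>1\}}{m_j}+\#\{k\ge0:\alpha\zeta_k>1\}.$$
The sequence $\zeta_k$ is essentially the classical one of [3, 19]. The sum over $j$ is new. Roughly, it counts clusters of mass $m$ that are surrounded by an annulus of logarithmic width at least $1/(\alpha m)$ carrying no more mass than the cluster.

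Let $\kappa_d=(2\pi)^{-d}|B(0,1)|$, so that $\kappa_2=1/4\pi$.

**Theorem 1.** *Let $s=d/2$, $0\le V\in L^1_{\rm loc}(\mathbb R^d)$ and $V\ne0$. As $\alpha\to\infty$:*

1. *For each $p\ge1$, $N(\alpha V)=O(\alpha^p)$ if and only if $V\in L^1$ and $\mathcal C(\alpha)=O(\alpha^p)$.*
2. *Weyl's law $\alpha^{-1}N(\alpha V)\to\kappa_d\int V<\infty$ holds if and only if $V\in L^1$ and $\mathcal C(\alpha)=o(\alpha)$.*

### Two-sided estimates

Let $s\ge d/2$, $\beta=s-d/2$ and $V\ge0$. We define two kinds of *wells* for $V$.

**Cube wells.** Let $Q$ be a cube with centre $z$ and diameter $r$. The ball $B(z,3r)$ is a well if
$$r^{2\beta}\int_QV>1\quad(\beta>0),\qquad \iint_{Q\times Q}V(x)V(y)\log\frac{2r}{|x-y|}\,dx\,dy>\int_QV\quad(\beta=0).$$

**Shell wells,** defined only when $\beta\in\{0,1,2,\dots\}$. Let $I$ be a bounded open interval with $|I|\ge1$, and let $3I$ be its concentric triple. The set $\{x:\log|x-z|\in3I\}$ is a well of *length* $|I|$ if
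$$|I|\int_{\log|x-z|\in I}|x-z|^{2\beta}V(x)\,dx>1.$$

Let $w(V)\in[0,\infty]$ be the maximal number of pairwise disjoint wells.

**Theorem 2.** *For $s\ge d/2$ there are $c,C>0$, depending only on $d$ and $s$, such that for all $0\le V\in L^1_{\rm loc}$,*
$$c\,w(cV)\le N(V)\le C\,w(CV).$$

In particular, $N(\alpha V)=O(\alpha^p)$ if and only if $w(\alpha V)=O(\alpha^p)$, throughout the range of $s$ studied in [4].

A *ring* is an open ball or an annulus $\{r<|x-z|<R\}$ with $0<2r<R<\infty$. For a ring $A$ and $K\ge1$, the ring $KA$ is obtained by replacing $R$ with $KR$ and $r$ with $r/K$. We say that $A$ *binds* $V$ if $\mathcal E(u)<\int V|u|^2$ for some $u\in C_c^\infty(A)$. Let $\nu_K(V)$ be the maximal number of rings $A_i$ that bind $V$ and have pairwise disjoint $KA_i$. Write $\nu=\nu_1$.

**Theorem 3.** *Let $s>0$, $0<\varepsilon<1$ and $K\ge1$. For every real $V\in L^1_{\rm loc}(\mathbb R^d)$,*
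$$\varepsilon\,\nu((1-\varepsilon)V)\le N(V)\le C_{d,s,\varepsilon,K}\,\nu_K((1+\varepsilon)V).$$

Disjoint annuli were used for lower bounds by Grigor'yan, Netrusov and Yau [9]. The new point is that they also give the upper bound. We pierce all binding rings by a small finite set $S$, and then localize to rings that avoid $S$ at the cost of $O(|S|)$ linear conditions. We make no attempt to optimize constants.

## 2. Preliminaries

Constants depend on $d$, $s$ and any indicated parameters. Write $s=k+\sigma$ with $k=\lfloor s\rfloor$. Then $\mathcal E(u)=\int\Gamma(u)\,dx$, where
$$\Gamma(u)=|\nabla^ku|^2\quad(\sigma=0),\qquad \Gamma(u)(x)=c_{d,\sigma}\int\frac{|\nabla^ku(x)-\nabla^ku(y)|^2}{|x-y|^{d+2\sigma}}dy\quad(\sigma>0).$$
Let $\mathcal E_B$ be the same form with all integrations restricted to $B$. We use two elementary facts.

**(T)** A nonnegative form $q$ on a finite-dimensional Hilbert space satisfies $q(u)<\lambda\|u\|^2$ for all nonzero $u$ in a subspace of codimension at most $\lambda^{-1}\operatorname{Tr}q$.

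**(F)** If a ring has outer radius at least $4\rho$, then each of its points lies in the closure of a ball of radius $\rho$ contained in the ring.

The next two lemmas adapt standard ideas of computational geometry: greedy piercing of fat sets, and the linear size of well-separated decompositions [5].

**Lemma 4.** *If a family of rings has at most $n$ pairwise disjoint members, then some set of at most $C_dn$ points meets the closure of every member.*

*Proof.* First consider only the members with outer radius at least $\eta>0$. Choose one, $A_1$, with centre $z_1$ and outer radius $R_1$ less than twice the infimum. By (F), every member meeting $A_1$ contains a ball of radius $R_1/8$ inside $B(z_1,2R_1)$. So $C_d$ points pierce all of these members. Discard them and repeat. The chosen rings are disjoint, so the process stops after at most $n$ steps. Finally, let $\eta\to0$ along a sequence for which each of the points converges in $\mathbb R^d\cup\{\infty\}$. ∎

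Let $S$ be finite and $M\ge1$. A dyadic cube $Q$ of side $\ell$ is *$M$-active* if there are $z,z'\in S$ within distance $M\ell$ of $Q$ with $|z-z'|\ge\ell/M$.

**Lemma 5.** *There are at most $C_M|S|$ $M$-active cubes.*

*Proof.* Put $S_i=S$ for very negative $i$, and let $S_i$ be a maximal $2^i$-separated subset of $S_{i-1}$. Every point of $S$ is within $2^{i+1}$ of $S_i$. Fix a large integer $b=b(d,M)$.

If $Q$ is active with side $2^i$, then two distinct points of $S_{i-b}$ lie within $2M2^i$ of $Q$. They cannot both belong to $S_{i+b}$. Hence $Q$ is within $2M2^i$ of a point of $S_{i-b}\setminus S_{i+b}$. A given point lies in this set for at most $2b$ values of $i$, and it accounts for boundedly many cubes for each such $i$. ∎

**Lemma 6.** *Let $\lambda$ be a measure on $\mathbb R$, let $-\infty\le a<b<\infty$, and let $t>0$. Suppose $|I|\lambda(I)\le1$ for all open intervals with $|I|\ge t/2$ and $\overline{3I}\subset(a,b)$. Then $\lambda([a+t,b-t])\le20/t$.*

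*Proof.* For $D=(5/4)^it\le(b-a)/2$ with $i\ge0$, take the intervals of length $D/2$ centred at $b-D$ and, if $a$ is finite, at $a+D$. They are admissible and cover $[a+t,b-t]$. Their reciprocal lengths sum to at most $20/t$. ∎

## 3. Proof of Theorem 3

**Proposition 7.** *Let $S\ne\emptyset$ be finite, $\Omega=\mathbb R^d\setminus S$, $K\ge1$ and $\varepsilon>0$. There are finitely many real $\chi_i\in C^\infty(\Omega)$ with $\sum\chi_i^2=1$, and a subspace $X\subset C_c^\infty(\Omega)$ of codimension at most $C_{\varepsilon,K}|S|$, such that for $u\in X$:*

*(a) each $\chi_iu$ is supported in a ring $A$ with $\overline{KA}\cap S=\emptyset$;*

*(b) $\sum_i\mathcal E(\chi_iu)\le(1+\varepsilon)\mathcal E(u)$.*

*Proof.* Constants may depend on $K$. Let $\delta(x)=\operatorname{dist}(x,S)$ and
$$\Sigma_M(x)=S\cap\overline B(x,M\delta(x)),\qquad T_M=\{x\in\Omega:\operatorname{diam}\Sigma_M(x)\ge\delta(x)/M\}.$$
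Put $M_0=10K$. Take a locally finite Whitney cover of $\Omega$ by balls $B_\gamma=B(x_\gamma,\delta(x_\gamma)/M_0)$ with bounded overlap. Take a partition of unity $0\le\phi_\gamma\in C_c^\infty(B_\gamma)$ with $|\nabla^l\phi_\gamma|\le C_l\delta^{-l}$.

If $x\in T_M$, the dyadic cube containing $x$ with side in $(\delta(x)/2,\delta(x)]$ is $2M$-active. So Lemma 5 gives
$$\#\{\gamma:B_\gamma\cap T_M\ne\emptyset\}\le C_M|S|.\tag{3.1}$$

*Step 1: the partition.* If $x_\gamma\in T_{M_0}$, give $\gamma$ a label of its own. Otherwise label $\gamma$ by the set $\Sigma_{M_0}(x_\gamma)$. Let $\psi_i$ be the sum of the $\phi_\gamma$ with label $i$, and put $\chi_i=\psi_i/(\sum_{i'}\psi_{i'}^2)^{1/2}$. The vector $\chi=(\chi_i)$ satisfies $|\chi|=1$ and $|\nabla^l\chi|\le C_l\delta^{-l}$.

For labels of the first kind, (a) holds with $A=B_\gamma$. For a label $\Sigma$, fix $z\in\Sigma$ and put $a=\operatorname{diam}\Sigma$ and $b=\operatorname{dist}(z,S\setminus\Sigma)\le\infty$. If $\gamma$ has this label and $\delta=\delta(x_\gamma)$, then $a<\delta/(10K)$, $b>8K\delta$, and $0.9\delta<|y-z|<1.2\delta$ on $B_\gamma$. Thus $\chi_iu$ has compact support in $\{4Ka<|y-z|<b/(4K)\}$. This gives (a).

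*Step 2: $\chi$ is locally constant off $T_M$.* Let $M$ be large, and let $x\in\Omega\setminus T_M$. Let $z\in S$ be nearest to $x$, and define $a,b$ as above with $\Sigma=\Sigma_M(x)$. Then
$$a<\delta(x)/M,\qquad b>(M-1)\delta(x).\tag{3.2}$$
For $2a<|y-z|<b/2$ we have $|y-z|/2\le\delta(y)\le|y-z|$. Hence every $y$ with $4M_0a<|y-z|<b/(4M_0)$ satisfies $\Sigma_{M_0}(y)=\Sigma$ and $y\notin T_{M_0}$. Therefore
$$\chi\text{ is constant on }\{8M_0a<|y-z|<b/(8M_0)\}\supset\{\delta(x)/2\le|y-z|\le2\delta(x)\}.\tag{3.3}$$

*Step 3: the linear conditions.* Let
$$\mathcal L(u)=\sum_{\gamma:\,B_\gamma\cap T_M\ne\emptyset}\ \sum_{0\le l<s}\delta(x_\gamma)^{2(l-s)}\int_{B_\gamma}|\nabla^lu|^2.$$
Let $\eta>0$. By Rellich's theorem and scaling, the inner sum is at most $\eta\,\mathcal E_{B_\gamma}(u)$ if $u$ satisfies $C_\eta$ linear conditions. By (3.1) and bounded overlap,
$$\mathcal L(u)\le C\eta\,\mathcal E(u)\quad\text{on a subspace of codimension at most }C_{M,\eta}|S|.\tag{3.4}$$

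*Step 4: the localization error.* In this step the constants do not depend on $M$. Write $\nabla^k(\chi u)=\chi f+R$ with $f=\nabla^ku$. The remainder $R$ vanishes off $T_M$ and involves only derivatives of $u$ of order less than $k$. If $\sigma=0$, then $\|R\|_2^2\le C\mathcal L(u)$, and (b) follows from (3.4).

Let $\sigma>0$, and let $[\,\cdot\,]$ be the $\dot H^\sigma$ seminorm. Bounded overlap gives $[R]^2\le C\sum[\phi_\gamma R]^2$. Using $[g]^2\le\rho^{-2\sigma}\|g\|_2^2+\rho^{2-2\sigma}\|\nabla g\|_2^2$ with $\rho=\delta(x_\gamma)$, we obtain $[R]^2\le C\mathcal L(u)$. Next,
$$[\chi f]\le[f]+C\Big(\int\Theta|f|^2\Big)^{1/2},\qquad \Theta(x):=\int\frac{|\chi(x)-\chi(y)|^2}{|x-y|^{d+2\sigma}}dy\le C\delta(x)^{-2\sigma}.$$
In particular $\int_{T_M}\Theta|f|^2\le C\mathcal L(u)$.

For $x\notin T_M$, (3.3) gives $\Theta(x)\le C(a^d\delta(x)^{-d-2\sigma}+b^{-2\sigma})$. Put $L=\sqrt M$ and
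$$Y_x=\{La<|y-z|<2La\}\cup\{b/L<|y-z|<2b/L\}.$$
The first set is empty if $a=0$, and the second is empty if $b=\infty$. For large $M$, (3.2) shows that every $y\in Y_x$ lies in $T_M$ and satisfies $|x-y|\ge\delta(y)/2$. Moreover,
$$\int_{Y_x}\frac{dy}{|x-y|^{d+2\sigma}}\ge c\big(L^da^d\delta(x)^{-d-2\sigma}+L^{2\sigma}b^{-2\sigma}\big)\ge cL^\sigma\Theta(x).$$
Consequently
$$\Theta(x)|f(x)|^2\le CL^{-\sigma}\int_{y\in T_M,\ |x-y|\ge\delta(y)/2}\frac{|f(x)-f(y)|^2+|f(y)|^2}{|x-y|^{d+2\sigma}}\,dy .$$
The integral of the right side over $x$ is at most $CL^{-\sigma}(\mathcal E(u)+\mathcal L(u))$. Altogether,
$$\Big(\sum_i\mathcal E(\chi_iu)\Big)^{1/2}\le(1+CM^{-\sigma/4})\,\mathcal E(u)^{1/2}+C\mathcal L(u)^{1/2}.$$
Choose $M$ large and then $\eta$ small in (3.4). ∎

**Proof of Theorem 3.** *Lower bound.* Suppose $n$ disjoint rings bind $(1-\varepsilon)V$. Choose $u_i$ supported in them with $\int V|u_i|^2=1$ and $\mathcal E(u_i)<1-\varepsilon$. On their span, $\int V|u|^2$ is a squared Hilbert norm, and $\operatorname{Tr}\mathcal E<(1-\varepsilon)n$. By (T), $N(V)\ge\varepsilon n$.

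*Upper bound.* Let $n=\nu_K((1+\varepsilon)V)<\infty$. If $n=0$, no ball binds $V$, so $N(V)=0$. Otherwise Lemma 4 gives a set $S$ with $|S|\le Cn$ that meets $\overline{KA}$ for every ring $A$ binding $(1+\varepsilon)V$. For $u\in X$, Proposition 7 gives
$$(1+\varepsilon)\int V|u|^2=\sum_i(1+\varepsilon)\int V|\chi_iu|^2\le\sum_i\mathcal E(\chi_iu)\le(1+\varepsilon)\mathcal E(u).$$
So negative subspaces of $C_c^\infty(\mathbb R^d\setminus S)$ have dimension at most $C_{\varepsilon,K}\,n$.

Now let $Z\subset C_c^\infty(\mathbb R^d)$ be a finite-dimensional negative subspace. The functions whose derivatives of order at most $k$ vanish on $S$ form a subspace $Z'$ of codimension at most $Cn$. Let $\theta\in C_c^\infty$ equal $1$ near $0$, and put $\theta_t(x)=\sum_{z\in S}\theta((x-z)/t)$. For $u\in Z'$ we have $\theta_tu\to0$ uniformly and in $H^{k+1}$ as $t\to0$. So for small $t$, $(1-\theta_t)Z'$ is a negative subspace of $C_c^\infty(\mathbb R^d\setminus S)$ of dimension $\dim Z'$. ∎

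## 4. Proof of Theorem 2

Let $V\ge0$ and $d\mu=V\,dx$. We use that the kernel $\mathcal G$ of $(1-\Delta)^{-d/2}$ satisfies $\mathcal G(x)\asymp\log(2/|x|)$ for $|x|\le1$.

**Lemma 8.** *Every well for $V$ binds $CV$. For a shell well, the test function can be supported in $\{\log|x-z|\in2I\}$.*

*Proof.* For a cube well, scale to $r=1$. If $\beta>0$, use a bump function equal to $1$ on $Q$. If $\beta=0$, then
$$\|V1_Q\|^2_{H^{-d/2}}=\iint_{Q\times Q}\mathcal G(x-y)\,d\mu\,d\mu>c\mu(Q).$$
By duality, some $u\in C_c^\infty$ satisfies $|\int_Qu\,d\mu|^2>c\mu(Q)\|u\|^2_{H^{d/2}}$. Hence $\int_Q|u|^2d\mu>c\|u\|_{H^{d/2}}^2$. Multiply $u$ by the bump function.

For a shell well, we may take $z=0$ and $I=(0,L)$. Fix a smooth $\theta$ with $\theta=1$ for $|x|\le1$ and $\theta=0$ for $|x|\ge e^{1/8}$. Put $\varphi_t(x)=x_i^\beta\theta(e^{-t}x)$. Then $|\xi|^s|\hat\varphi_t(\xi)|=e^{td/2}F(e^t\xi)$ with $F\in L^1\cap L^\infty$, so $|\mathcal E(\varphi_t,\varphi_{t'})|\le Ce^{-d|t-t'|/2}$. Let
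$$u=\frac4L\int_L^{5L/4}\varphi_t\,dt-\frac4L\int_{-3L/8}^{-L/8}\varphi_t\,dt .$$
Then $\mathcal E(u)\le C/L$, the support of $u$ is as claimed, and $u=x_i^\beta$ for $\log|x|\in I$. For some coordinate $i$ we therefore have $\int V|u|^2\ge c/L$. ∎

The next lemma is a form of the Kerman–Sawyer trace inequality [11]. We give the dyadic proof; compare [1].

**Lemma 9.** *Let $Q$ have centre $z$ and diameter $r$, and let $B=B(z,r)$. If $B(z,3r)$ contains no well, then for smooth $f$,*
$$\int_QV|f|^2\le C\Big(\mathcal E_B(f)+r^{-2s}\int_B|f|^2\Big).$$

*Proof.* Scale to $r=1$. By the extension theorem it suffices to prove $\int_QV|f|^2\le C\|f\|_{H^s}^2$. For $\beta>0$ this follows from $H^s\subset L^\infty$.

Let $\beta=0$, and let $P,P'$ range over the dyadic subcubes of $Q$. Since there are no wells,
$$\sum_{P'\subset P}\mu(P')^2\le\iint_{P\times P}\log_2\frac{2\operatorname{diam}P}{|x-y|}\,d\mu\,d\mu\le2\mu(P).$$
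The dyadic Carleson embedding theorem [15] states that $\sum_{P'\subset P}a_{P'}\le A\mu(P)$ for all $P$ implies $\sum_Pa_P\,(\mu(P)^{-1}\int_Pg\,d\mu)^2\le4A\int g^2d\mu$. We apply it with $a_P=\mu(P)^2$. On $Q\times Q$ we have $\mathcal G(x-y)\le C\sum_P1_P(x)1_{3P}(y)$. So, for $g$ supported in $Q$,
$$\|gV\|_{H^{-d/2}}^2\le C\sum_P\Big(\int_P|g|\,d\mu\Big)^2\le C\int|g|^2d\mu .$$
The claim follows by duality. ∎

**Lemma 10.** *Let $K=20\sqrt d$. If $KA$ contains no well, then $\int V|u|^2\le C\mathcal E(u)$ for all $u\in C_c^\infty(A)$.*

*Proof.* If $A$ is a ball of radius $R$, apply Lemma 9 to its circumscribed cube and use $\|u\|_2^2\le CR^{2s}\mathcal E(u)$.

Let $A$ be an annulus centred at $0$. Let $D_l=\{2^{l-1}\le|x|<2^l\}$, and let $l_0\le l\le l_1$ be the indices for which $D_l$ meets $A$. Put $n=\lfloor\beta\rfloor$. For $l\in\mathbb Z$, let $p_l=\sum_{|\gamma|\le n}c_{l,\gamma}x^\gamma$ be the best approximation to $u$ in $L^2(B(0,2^{l+1}))$, and let $2^{ls}\omega_l$ be the error.

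Take a Littlewood–Paley decomposition $u=\sum u_j$, with $|\xi|\asymp2^{-j}$ on the support of $\hat u_j$. Use Plancherel's theorem for $j\le l$. Use Taylor's formula and Bernstein's inequality for $j>l$. This gives
$$\omega_l\le C\sum_j\min\{2^{(j-l)s},2^{(l-j)(n+1-\beta)}\}\,\mathcal E(u_j)^{1/2},\qquad\text{so}\qquad\sum_l\omega_l^2\le C\mathcal E(u).$$

Cover each $D_l$, $l_0\le l\le l_1$, by boundedly many cubes of diameter $2^l/100$ that meet it. Apply Lemma 9 to $u-p_l$. Since $n<s$, we have $\mathcal E_B(u-p_l)=\mathcal E_B(u)$. Bounded overlap gives
$$\sum_{l_0\le l\le l_1}\int_{D_l}V|u-p_l|^2\le C\mathcal E(u).$$
Lemma 9 with $f=1$ shows that $b_l:=\int_{D_l}|x|^{2\beta}V\le C$. It remains to prove, for each $\gamma$, that
$$\sum_{l_0\le l\le l_1}2^{2l(|\gamma|-\beta)}|c_{l,\gamma}|^2\,b_l\le C\mathcal E(u).\tag{4.1}$$

Write $c_l=c_{l,\gamma}$. Equivalence of norms on polynomials gives $|c_{l+1}-c_l|\le C2^{l(\beta-|\gamma|)}(\omega_l+\omega_{l+1})$. Also $c_l=0$ for $l\le l_0-2$. If $|\gamma|<\beta$, then (4.1) follows by summing the increments from below and applying Young's inequality.

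Let $|\gamma|=\beta$, so that $\beta$ is an integer. Since $u=0$ on $D_{l_1+1}$, we have $|c_{l_1}|\le C\omega_{l_1}$. Hence
$$|c_{l_0}|^2+|c_{l_1}|^2+\sum_l|c_{l+1}-c_l|^2\le C\mathcal E(u).$$
There are no shell wells in $KA$, so Lemma 6 gives $\sum_{l_0+i\le l\le l_1-i}b_l\le C/(1+i)$ for $i\ge0$. The sequence $g_i=|c_{l_0}|+\sum_{l_0\le l<l_0+i}|c_{l+1}-c_l|$ is nondecreasing and dominates $|c_{l_0+i}|$. Summation by parts and Hardy's inequality give
$$\sum_{l_0\le l\le(l_0+l_1)/2}b_l|c_l|^2\le C\sum_{i\ge0}\frac{g_i^2}{(1+i)^2}\le C\mathcal E(u).$$
The other half of the sum is treated symmetrically. ∎

Lemma 8 gives $w(V)\le\nu(CV)$. Lemma 10 gives $\nu_K(V)\le w(CV)$. Theorem 2 now follows from Theorem 3. ∎

## 5. Wells and clusters

From now on $s=d/2$. Let $w_L(V)$ be the maximal number of disjoint shell wells of length at least $L$.

Suppose $\alpha\zeta_k>1$ and $k\ge1$. Then one of the two halves of $(2^k,2^{k+1})$ defines a shell well for $4\alpha V$ centred at $0$, with $3I\subset(2^{k-1},2^{k+2})$. Hence
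$$\#\{k:\alpha\zeta_k>1\}\le3w_L(4\alpha V)+C_L.\tag{5.1}$$
This does not require $V\in L^1$. So if $N(\alpha V)<\infty$ for some $\alpha>0$, then $(\zeta_k)$ is bounded by Theorem 2, and therefore $V\in L^1$. We assume from now on that $0\ne V\in L^1$.

Each $r_j$ is $1$-Lipschitz, is bounded away from $0$, and equals $|x|+O(1)$ at infinity. So each $\ell_j$ is bounded and tends to $0$ at infinity. The Lipschitz property also gives
$$r_{j+1}(z)\le\rho<e^t\rho\le r_j(z)\quad\Longrightarrow\quad\Phi_j\ge m_j(t-3)\ \text{ on }B(z,\rho).\tag{5.2}$$
Indeed, on this ball $r_{j+1}\le2\rho$ and $r_j\ge(e^t-1)\rho$.

By Lebesgue's differentiation theorem, $\ell_j\to(\log2)/d<1$ $\mu$-almost everywhere. Hence $\mu\{\ell_j>1\}\to0$, and for every fixed $A$,
$$\sum_{j:\ 1/m_j\le A\alpha}\frac{\mu\{\ell_j>1\}}{m_j}=o(\alpha).\tag{5.3}$$

**Proposition 11.** *For each $L\ge1$, $\ \mathcal C(\alpha)\le C_d\,w_L(800\alpha V)+o(\alpha)$.*

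*Proof.* Put $t_j=1/(10\alpha m_j)$ and $E_j=\{\alpha\Phi_j>1\}=\{\ell_j>1+10t_j\}$. By (5.1) and (5.3), it suffices to bound $\sum\mu(E_j)/m_j$ over the $j$ with $t_j\ge2L$. We may assume $w_L(800\alpha V)<\infty$.

By Lemma 4 there is a set $S$ with $|S|\le C_dw_L(800\alpha V)$ that meets the closure of every shell well for $800\alpha V$ of length at least $L$. Let $t=t_j\ge2L$ and $0\le a<b$. Lemma 6 gives
$$S\cap\{a<|y-z|<b\}=\emptyset\quad\Longrightarrow\quad\mu\{e^ta\le|y-z|\le e^{-t}b\}\le m_j/4.\tag{5.4}$$

Apply the Vitali covering lemma to the balls $B=B(x,\rho)$ with $x\in E_j$ and $\rho=r_{j+1}(x)$. Their radii are bounded, $\mu(B)=m_j/2$, and $\mu(e^{10t}B)\le m_j$. So we obtain a disjoint subfamily $\mathcal B_j$ with $|\mathcal B_j|\ge\mu(E_j)/m_j$.

Let $B\in\mathcal B_j$. By (5.4) with centre $x$ and $a=0$, there is a point $z\in S\cap e^tB$. Put
$$a=\max\{|z'-z|:z'\in S,\ |z'-z|<e^{3t}\rho\}.$$
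Since $B\subset B(z,e^{2t}\rho)$, (5.4) gives $\mu(B\cap B(z,e^ta))\ge m_j/4$. In particular $a>0$. Assign to $(j,B)$ the dyadic cube $Q\ni z$ with diameter in $(a/2,a]$. This cube is $2\sqrt d$-active.

Let $D_j(Q)$ be the ball concentric with $Q$ of radius $3e^{t_j}\operatorname{diam}Q$. Then $B(z,e^ta)\subset D_j(Q)\subset e^{10t}B$, so
$$m_j/4\le\mu(B\cap D_j(Q))\le\mu(D_j(Q))\le m_j .$$
For fixed $Q$, the balls $D_j(Q)$ increase with $j$, while $m_j$ halves at each step. So $Q$ is assigned at no more than three levels $j$, and to no more than four balls at each level. Lemma 5 gives $\sum_j|\mathcal B_j|\le C_d|S|$. ∎

For the converse, fix $q>1$ and let $h(t)=\min\{t^q,t^{1/2}\}$. Define
$$\mathcal H(\alpha)=\sum_j\frac1{m_j}\int h(\alpha\Phi_j)\,d\mu+\sum_kh(\alpha\zeta_k)=\int_0^\infty\mathcal C(\alpha/t)\,h'(t)\,dt.\tag{5.5}$$

**Proposition 12.** *For every $\Lambda\ge1$ there is $\eta=\eta(\Lambda)>0$ such that, for all measurable $F$ and all $\alpha>4\Lambda/m_0$,*
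$$w(\alpha V1_F)\le\frac{\alpha m_0}\Lambda+\frac{\alpha\mu(F)}\eta+C_q\mathcal H(\alpha)+C_V .$$

*Proof.* Take finitely many disjoint wells for $\alpha V1_F$. The first two terms bound the number of wells $W$ that violate
$$\alpha\mu(W)\le\Lambda,\qquad\alpha\mu(W\cap F)\le\eta.$$
So assume both inequalities hold. Note that $2\Lambda/\alpha<m_1$. Call
$$\operatorname{ch}(W)=\sum_jm_j^{-1}\int_Wh(\alpha\Phi_j)\,d\mu$$
the *charge* of $W$. The charges sum to at most $\mathcal H(\alpha)$.

**Cube wells.** We show that $\operatorname{ch}(W)\ge c_q$. Let $m=\mu(Q\cap F)$, so that $0<\alpha m\le\eta$. For $x\in Q$ we have $B(x,2r)\subset W$, and hence $2r<r_1(x)$. Therefore
$$\int_{Q\cap F}\log\frac{2r}{|x-y|}\,d\mu(y)\le\int_0^{2r}\min\{m,\mu(B(x,t))\}\frac{dt}t\le\sum_{j:\ r_{j+1}(x)<2r}\min\{m,m_j\}\,\ell_j(x).$$
Every $j$ in this sum satisfies $\alpha m_j\le2\Lambda$. So, for small $\eta$,
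$$3\alpha\sum\min\{m,m_j\}\le3\eta\big(3+\log_2(2\Lambda/\eta)\big)\le\tfrac12 .$$
Put $\Psi_j(x)=\alpha m_j(\ell_j(x)-3)_+$ if $r_{j+1}(x)<2r$, and $\Psi_j(x)=0$ otherwise. The inequality defining the well now gives
$$\sum_j\min\Big\{1,\frac m{m_j}\Big\}\,\frac1m\int_{Q\cap F}\Psi_j\,d\mu>\frac12.\tag{5.6}$$

Suppose $\Psi_j(x)\ge1/8$ for some $j$ and some $x\in Q$. By (5.2), $\alpha\Phi_j\ge1/8$ on $B(x,r_{j+1}(x))\subset W$. So $\operatorname{ch}(W)\ge h(1/8)/2$.

Otherwise, the terms of (5.6) with $m_j>m$ sum to at most $1/4$. Also $\Psi_j^q\le h(\alpha\Phi_j)$ on $Q$, and Hölder's inequality gives
$$\frac14\le\sum_{m_j\le m}\Big(\frac{m_j}m\operatorname{ch}(W)\Big)^{1/q}\le C_q\operatorname{ch}(W)^{1/q}.$$

**Shell wells.** Write $I=(\tau,\tau+L)$. The *core* $\{\log|y-z|\in I\}$ carries more than $1/(\alpha L)$ of the measure $1_F\mu$. So $L>1/\eta$ is large. Let $\rho=e^{\tau-L}$ and call $\overline B(z,\rho)$ the *hole*. Put $f(t)=\mu(B(z,e^t))$ and $H=f(\tau-L)$. If $|x-z|\le2\rho$, then the shell
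$$D_x=\{y:\tau-1<\log|y-x|<\tau+L+1\}$$
contains the core, surrounds the hole, and lies in $W\cap B(z,e^{\tau+L+2})$. There are three cases.

*Case (a): $f(\tau+L+2)\ge2H$.* Let $J=[\tau+L+2,\tau+2L)$. For $t\in J$, at least half of the mass of $B(z,e^t)$ lies in $W$, so $1/L<\alpha f(t)\le2\Lambda$. Split $J$ into the intervals $J_j=\{t\in J:m_{j+1}\le f(t)<m_j\}$. Only indices $j\ge1$ with $1/L<\alpha m_j\le4\Lambda$ occur.

If $|J_j|\le3+1/(4\alpha m_j)$ held for all of them, we would get
$$L-2\le3+3\log_2(4\Lambda L)+L/2 .$$
This is false when $\eta$ is small. So some $J_j=[t_1,t_2)$ is longer than that. By (5.2), $\alpha\Phi_j\ge1/4$ on $B(z,e^{t_1})$. Hence $\operatorname{ch}(W)\ge h(1/4)/4$.

*Case (b): $f(\tau+L+2)<2H$ and $H\le m_2$.* Give $W$ the index $j\ge1$ for which $m_{j+2}<H\le m_{j+1}$. For $x$ in the hole,
$$D_x\subset\{r_{j+2}(x)<|y-x|<r_j(x)\}.$$
Suppose $x$ lies in the holes of $n=n_j(x)\ge1$ wells of index $j$, with lengths $L_i$. Their shells $D_x$ are disjoint, so
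$$\sum_i(L_i+2)\le\ell_j(x)+\ell_{j+1}(x),\qquad\sum_i\frac1{L_i}\le\alpha m_j .$$
By Cauchy–Schwarz, $n^2\le\alpha\Phi_j(x)+2\alpha\Phi_{j+1}(x)$. Since $n\ge1$, this implies
$$n_j(x)\le C_q\big(h(\alpha\Phi_j(x))+h(\alpha\Phi_{j+1}(x))\big).$$
The number of wells of index $j$ is at most $m_{j+2}^{-1}\int n_j\,d\mu$. So there are at most $C_q\mathcal H(\alpha)$ wells in this case.

*Case (c): $H>m_2$.* Fix $R_0\ge e^3$ with $\mu\{|y|\ge R_0\}<m_2$. Then the hole meets $B(0,R_0)$, and $\rho\ge\inf r_2>0$. If $\rho\le R_0$, then $W$ contains a ball of radius $\inf r_2$ inside $B(0,5R_0)$. There are at most $C_V$ such wells.

If $\rho>R_0$, then $|z|\le2\rho$ and $\tau-1>L+2$. Choose $k$ with $2^k\le\tau-1<2^{k+1}$. Then $D_0\subset\{2^k\le\log|y|<2^{k+2}\}$. If $n\ge1$ wells have the same $k$, then
$$\sum_iL_i\le2^{k+2},\qquad\sum_i1/L_i\le2^{-k}\alpha(\zeta_k+\zeta_{k+1}).$$
Thus $n^2\le4\alpha(\zeta_k+\zeta_{k+1})$, and so $n\le C_q(h(\alpha\zeta_k)+h(\alpha\zeta_{k+1}))$. Sum over $k$. ∎

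## 6. Weyl's law

The last ingredient shows that long shell wells create bound states in addition to those counted by Weyl's law.

**Proposition 13.** *There is $c=c(d)>0$ with the following property. For $0\le V\in L^1$ and $\varepsilon_0>0$ there is $L$ such that, for all large $\alpha$,*
$$N(\alpha V)\ge\Big(\kappa_d\int V-\varepsilon_0\Big)\alpha+\tfrac12\,w_L(c\alpha V).$$

*Proof.* Fix a small $\varepsilon>0$, and $\eta>0$ with $16\sqrt\eta<\varepsilon$.

*Step 1: plane waves.* Choose $V_0=\sum v_Q1_Q$, a finite sum over disjoint open cubes with $v_Q>0$, and $\chi\in C_c^\infty(\bigcup Q)$ with $0\le\chi\le1$, such that
$$\|V-V_0\|_1+\|\chi^2V-V_0\|_1\le\eta .$$
Let $X$ be the span of the functions
$$e_{Q,\xi}=(\alpha v_Q|Q|)^{-1/2}1_Q\,e^{i\xi\cdot x},\qquad\xi\in2\pi|Q|^{-1/d}\mathbb Z^d,\quad|\xi|^d\le(1-\varepsilon)\alpha v_Q .$$
They are orthonormal for the norm $\|f\|_X^2=\alpha\int V_0|f|^2$. Counting lattice points gives $\dim X\sim(1-\varepsilon)\kappa_d\,\alpha\int V_0$. For large $\alpha$,
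$$\sum|e_{Q,\xi}|^2\le1,\qquad\sum\Gamma(\chi e_{Q,\xi})\le\alpha g,\tag{6.1}$$
where $g\in L^1$ does not depend on $\alpha$. The second bound holds because, for fixed $\phi\in C_c^\infty$, the definition of $\Gamma$ gives $\Gamma(\phi e^{i\xi\cdot x})\le(1+|\xi|)^dg_\phi$ with $g_\phi\in L^1$.

Write $f\in X$ as $\sum f_Q$. Leibniz's rule gives
$$\mathcal E(\chi f_Q)\le\|\chi f_Q\|_2\,\|\nabla^d(\chi f_Q)\|_2\le(1-\varepsilon+o(1))\,\alpha v_Q\|f_Q\|_2^2 .$$
The functions $\chi f_Q$ have separated supports, and the kernel of $(-\Delta)^{d/2}$ is bounded away from the diagonal. So the cross terms are $O(\|f\|_2^2)$. Hence, uniformly in $f\in X$,
$$\mathcal E(\chi f)\le(1-\varepsilon+o(1))\|f\|_X^2.\tag{6.2}$$

*Step 2: the wells.* Choose $R$ with $\int_{|x|\ge R}(V+g)\le\eta/2$. Take $n$ disjoint shell wells for $c\alpha V$ of length at least $L$. By (F), at most $C_R$ of them meet $B(0,R)$ and have outer radius at least $1$. Discard these.

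Put $\|u\|_V^2=\alpha\int V|u|^2$. If $c$ is small, Lemma 8 gives a function $u_i\ne0$ in each remaining well with $\mathcal E(u_i)\le\frac14\|u_i\|_V^2$. By (T), their span contains a subspace $U$ with $\dim U\ge(n-C_R)/2$ on which $\mathcal E(u)\le\frac12\|u\|_V^2$.

Let $G$ be the union of the supports of the $u_i$. By the support statement in Lemma 8 and the disjointness of the wells,
$$|G\cap B(0,R)|\le2e^{-dL/2}|B(0,R+2)| .$$
So we can fix $L$, independently of $\alpha$, such that $\int_G(V+g)\le\eta$.

*Step 3: the two spaces are almost orthogonal.* On $X$ consider the form
$$\mathfrak q(f)=\alpha\int|\chi^2V-V_0||f|^2+\alpha\int_GV|f|^2+\int_G\Gamma(\chi f).$$
By (6.1), $\operatorname{Tr}\mathfrak q\le2\alpha\eta$. By (T), $\mathfrak q(f)\le\sqrt\eta\|f\|_X^2$ on a subspace $X'$ of codimension at most $2\alpha\sqrt\eta$.

Let $f\in X'$ and $u\in U$. Since $u$ is supported in $G$,
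$$|\mathcal E(\chi f,u)|\le\Big(2\int_G\Gamma(\chi f)\Big)^{1/2}\mathcal E(u)^{1/2}\le\mathfrak q(f)^{1/2}\|u\|_V .$$
The same final bound holds for $\alpha|\int V\chi f\bar u|$. Together with (6.2), this gives, for large $\alpha$,
$$\mathcal E(\chi f+u)-\alpha\int V|\chi f+u|^2\le-\frac\varepsilon2\|f\|_X^2-\frac12\|u\|_V^2+4\eta^{1/4}\|f\|_X\|u\|_V .$$
The right side is negative unless $f=u=0$. Therefore
$$N(\alpha V)\ge\dim X-2\alpha\sqrt\eta+(n-C_R)/2 .$$
This proves the claim when $\varepsilon$ is small enough. ∎

We also need the classical upper bound for smooth potentials:
$$\limsup_{\alpha\to\infty}\alpha^{-1}N(\alpha V_1)\le\kappa_d\int V_1\qquad(0\le V_1\in C_c^\infty).\tag{6.3}$$
To see this, note that stereographic projection turns $\mathcal E$ into the form of the operator $P$ on $S^d$ with eigenvalue $l(l+1)\cdots(l+d-1)$ on spherical harmonics of degree $l$ [2]. It turns $V_1\,dx$ into a smooth density $\tilde V_1$. The operator $P$ is elliptic with principal symbol $|\xi|^d$. Apply Weyl's law on closed manifolds [10] to $(\tilde V_1+\epsilon)^{-1/2}P(\tilde V_1+\epsilon)^{-1/2}$, and let $\epsilon\to0$.

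**Proof of Theorem 1.** *Necessity.* We saw after (5.1) that $V\in L^1$. Proposition 11 and Theorem 2 give $\mathcal C(\alpha)\le CN(C\alpha V)+o(\alpha)$. This proves necessity in part 1.

Suppose Weyl's law holds, and let $\varepsilon_0>0$. Proposition 13 gives $L$ with $\limsup\alpha^{-1}w_L(c\alpha V)\le2\varepsilon_0$. Proposition 11 then gives $\limsup\alpha^{-1}\mathcal C(\alpha)\le C_d\varepsilon_0$. So $\mathcal C(\alpha)=o(\alpha)$.

*Sufficiency.* Suppose $\mathcal C(\alpha)=O(\alpha^p)$. Then $\mathcal C(1)<\infty$, so $(\zeta_k)$ is bounded. If $\sup\Phi_j>1+2m_j$, then by (5.2) the $j$-th term of $\mathcal C(1)$ is at least $1/2$. This happens for only finitely many $j$, so the $\Phi_j$ are uniformly bounded. Thus $\mathcal C$ vanishes near $0$, and $\mathcal C(\alpha)\le C_V\alpha^p$ for all $\alpha>0$.

Take $q=p+1$. Since $\int_0^\infty t^{-p}h'(t)\,dt<\infty$, (5.5) gives $\mathcal H(\alpha)=O(\alpha^p)$. Theorem 2 and Proposition 12, with $F=\mathbb R^d$ and $\Lambda=1$, give $N(\alpha V)=O(\alpha^p)$. This completes part 1.

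If $\mathcal C(\alpha)=o(\alpha)$, dominated convergence in (5.5) gives $\mathcal H(\alpha)=o(\alpha)$. Let $0<\varepsilon<1$ and $0\le V_1\in C_c^\infty$, and put $F=\{V>(1+\varepsilon)V_1\}$. Then $\mu(F)\le2\varepsilon^{-1}\|V-V_1\|_1$ and $V\le(1+\varepsilon)V_1+V1_F$. The negative index of quadratic forms is subadditive, so
$$N(\alpha V)\le N\Big(\frac{1+\varepsilon}{1-\varepsilon}\,\alpha V_1\Big)+N\Big(\frac\alpha\varepsilon V1_F\Big).$$
By (6.3), Theorem 2 and Proposition 12,
$$\limsup_{\alpha\to\infty}\frac{N(\alpha V)}\alpha\le\frac{1+\varepsilon}{1-\varepsilon}\,\kappa_d\int V_1+\frac C\varepsilon\Big(\frac{m_0}\Lambda+\frac{\mu(F)}{\eta(\Lambda)}\Big).$$
Let $V_1\to V$ in $L^1$, then $\Lambda\to\infty$, and then $\varepsilon\to0$. The matching lower bound is contained in Proposition 13. ∎

### An example

Let $1\ge a_1\ge a_2\ge\dots\ge0$. Let $V$ place mass $2^{-n}$ uniformly on the ball
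$$B_n=B(2^{-n}e_1,\rho_n),\qquad\rho_n=2^{-n-3}\exp(-2^na_n),\qquad n\ge1 .$$
For $x\in B_n$ we have $r_j(x)\asymp2^{-j}$ if $j<n$, and $r_j(x)\asymp2^{(n-j)/d}\rho_n$ if $j\ge n$. So on $B_n$ we have $\Phi_{n-1}=2a_n+O(2^{-n})$, and all other $\ell_j$ are uniformly bounded. By (5.3), the bounded ones contribute $o(\alpha)$ to $\mathcal C(\alpha)$. Theorem 1 therefore gives
$$N(\alpha V)=O(\alpha)\iff a_n=O(1/n),\qquad\text{Weyl's law holds}\iff a_n=o(1/n).$$
By contrast, $V\in L\log L$ only if $\sum a_n<\infty$. The logarithmic moments of $V$ about the origin have the same order of magnitude for every choice of $(a_n)$, so they detect neither threshold.
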